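\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cond}{\mathfrak n}
\newcommand{\defi}[1]{\textsf{#1}}

\begin{document}

\title[The integral Tate conjecture for genus one fibrations]{Noether--Lefschetz loci over finite fields and the integral Tate conjecture for genus one fibrations}
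\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the failure of the Noether--Lefschetz theorem over $\overline{\F}_p$ to construct curves on threefolds. For $p\geq5$ and $\ell\neq p$, we prove that the $\ell$-adic cycle map for one-cycles has torsion-free cokernel on every non-isotrivial genus one fibration over a surface over $\overline{\F}_p$ that has analytic rank zero and no multiple fibers. For a general ample family of plane cubics over $\PP^2$ or $\PP^1\times\PP^1$, we prove the strong integral Tate conjecture over the finite field itself. This gives Colliot-Th\'el\`ene's local--global principle for zero-cycles on families of K3 surfaces over $\F_q(t)$. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

The Noether--Lefschetz theorem says that a very general, sufficiently ample surface in a threefold has no divisor classes beyond those of the threefold. Ji proved this, up to torsion, over every algebraically closed field other than $\overline{\F}_p$ \cite{ji}. As she explains, the exception is forced by parity: an isometry of a quadratic space with the appropriate determinant has a fixed vector, so Frobenius fixes an extra cohomology class, which should be the class of a curve.

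These extra curves are expected to account for all the one-cycles that cohomology allows. Let $X$ be a smooth projective threefold over $\F_q$, let $k=\overline{\F}_p$, and let $\ell\neq p$. The \defi{integral Tate conjecture} for one-cycles predicts that the image of
\begin{equation}\label{eqn:geometric}
\CH_1(X_k)\otimes\Zl\longrightarrow H^4(X_k,\Zl(2))
\end{equation}
contains every class fixed by a power of Frobenius. Its \defi{strong form} predicts that
\begin{equation}\label{eqn:arithmetic}
\CH_1(X)\otimes\Zl\longrightarrow H^4(X,\Zl(2))
\end{equation}
is surjective. The Hodge-theoretic analogue is false \cite{kollar}. Schoen showed that the prediction for \eqref{eqn:geometric} follows from the Tate conjecture for all surfaces over finite fields \cite{schoen}. In this article we prove both predictions, with no conjectural input, for large classes of threefolds fibered in curves of genus one.

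\begin{thm}[Section~\ref{sec:closure}]\label{thm:closure}
Let $p\geq5$ and $\ell\neq p$. Let $f\colon X\to Y$ be a morphism from a smooth projective threefold onto a smooth projective surface over $k=\overline{\F}_p$, whose generic fiber $X_\eta$ is a smooth curve of genus one with nonconstant $j$-invariant. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item\label{item:local} \textup{(No multiple fibers.)} $X_\eta$ has a point over the strict henselization of $k(Y)$ at each divisorial valuation whose center on $Y$ is either a curve or a point with two-dimensional fiber.
\item\label{item:rank} \textup{(Analytic rank zero.)} No eigenvalue of Frobenius is a root of unity on the quotient of $H^2(X,\Ql(1))$ by the span of $f^*H^2(Y,\Ql(1))$, an ample class, and the divisors that do not dominate $Y$.
\end{enumerate}
Then the cokernel of \eqref{eqn:geometric} is torsion-free. If $Y$ satisfies the Tate conjecture, for instance if $Y$ is rational, then $X$ satisfies the integral Tate conjecture for one-cycles.
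\end{thm}

Condition~\ref{item:local} holds if $f$ has a rational section. Both conditions hold for every smooth ample divisor $X\subset\PP^2\times Y$ of degree $3$ on the first factor (Corollary~\ref{cor:cubics}). For two choices of $Y$ we can work over the finite field itself.

\begin{thm}[Section~\ref{sec:finite}]\label{thm:finite}
Let $p\geq5$, let $Y=\PP^2$ or $\PP^1\times\PP^1$, and let $X\subset\PP^2\times Y$ be a smooth ample divisor over $\F_q$ of degree $3$ on the first factor. If $X$ is general, then \eqref{eqn:arithmetic} is surjective for every $\ell\neq p$.
\end{thm}

Here general refers to an explicit Lefschetz condition (Definition~\ref{defn:general}), which holds on a dense Zariski open set in each multidegree. Theorem~\ref{thm:finite} includes the general bicubic Calabi--Yau threefold, as well as threefolds of Kodaira dimension two with arbitrarily large geometric genus.

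\begin{cor}\label{cor:main}
Let $X$ be as in Theorem~\ref{thm:finite} and let $\ell\neq p$.
\begin{enumerate}
\item\label{item:unramified} The group $H^3_{\mathrm{nr}}(X,\Ql/\Zl(2))$ is divisible.
\item\label{item:local_global} Suppose $Y=\PP^1\times\PP^1$, and let $Z$ be the generic fiber of a projection $X\to\PP^1$, a surface over $K=\F_q(t)$. Then $Z$ has a zero-cycle of degree one. If $(z_v)_v$ is a family of zero-cycles on the $Z_{K_v}$ that is orthogonal to $\Br(Z)[\ell^\infty]$, then for each $m$ there is a zero-cycle on $Z$ with the same class as $z_v$ in $H^4(Z_{K_v},\mathbb Z/\ell^m(2))$ for all $v$.
\item\label{item:sections} Suppose $Y=\PP^2$. Then the lines in $Y_k$ over which $X_k\to Y_k$ has a section are Zariski dense in the dual plane.
\end{enumerate}
\end{cor}

Part~\eqref{item:local_global} is Colliot-Th\'el\`ene's conjecture \cite[Conjecture 2.2]{ct} for $Z$. In tridegree $(3,2,e)$ it concerns K3 surfaces of arbitrarily large height $e$. Part~\eqref{item:sections} should be compared with \cite{ghms}: over $\mathbb C$, a genus one fibration with no rational section has no section over a very general curve of large degree.

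We do not settle the conjecture for all threefolds, and in particular not for hypersurfaces in $\PP^4$ (see Remark~\ref{rem:hypersurfaces}). Our only source of new curves is the Heegner point on an elliptic curve of analytic rank one over a function field. This is the reason for the genus one fibration and for hypothesis~\ref{item:rank}.

\subsection{Comparison with previously known results}
\begin{enumerate}
\item Schoen's theorem \cite{schoen} applies to all varieties but assumes the Tate conjecture for surfaces, which is open even for elliptic surfaces. The idea of combining monodromy with Chebotarev's theorem to find Tate classes on surface sections is his. We show that the surfaces can be chosen to be elliptic of analytic rank one.
\item Tian and Xu recently proved the strong form for separably rationally connected fibrations over a curve, and deduced the local--global principle for their generic fibers \cite{tian-xu}. The strong form was also known for conic bundles over surfaces satisfying the Tate conjecture \cite{parimala-suresh}, and for certain products of a curve and a $\CH_0$-trivial surface \cite{ct-scavia}. Over $k$, the conjecture is known for abelian threefolds \cite{totaro}. We know of no earlier proof of the strong form for the general member of a family of simply connected Calabi--Yau threefolds with $b_3>0$.
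\item Specializing a genus one fibration so that the Selmer group becomes as small as parity allows is the basis of Swinnerton-Dyer's method \cite{css}, which over number fields assumes that Tate--Shafarevich groups are finite. Our monodromy computation follows Katz's method of moments \cite{katz}. The cocycle argument in Section~\ref{sec:finite} is an integral and arithmetic counterpart of Schnell's tube mapping \cite{schnell}.
\end{enumerate}

\subsection{Outline}
As in \cite{ji}, we study curves on $X$ through sections of the relative Jacobian over curves $\Gamma\subset Y$. For Theorem~\ref{thm:closure}, we first modify a given class by algebraic ones until it lies on the surface $S=f^{-1}(\Gamma)$, where $\Gamma$ is very ample and the variable cohomology of $S$ has odd dimension. We then show that the monodromy group is open in the orthogonal group. It follows that Frobenius elements with a single fixed line exist, and that this line can be placed near any given non-isotropic line. A Heegner point makes the line algebraic.

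For Theorem~\ref{thm:finite} we cannot enlarge the ground field. Instead we multiply an element of degree one by Picard--Lefschetz reflections until its fixed space modulo $\ell$ is as small as possible. Each further reflection then creates exactly one new fixed vector, and these vectors detect every class in $H^3(X,\F_\ell(1))$.

Section~\ref{sec:preliminaries} collects the results that we use. The two theorems are proved in Sections~\ref{sec:closure} and~\ref{sec:finite}, which are independent of each other.

\section{Preliminaries}\label{sec:preliminaries}

Throughout, $p\geq5$, $k=\overline{\F}_p$, and $\ell\neq p$. We use resolution of singularities for projective varieties of dimension at most three, by projective morphisms that are isomorphisms over the smooth locus \cite{cossart-piltant}.

\subsection{Algebraic classes}
For a smooth projective variety $Z$ over $k$, a class in $H^{2i}(Z,\Zl(i))$ is \defi{algebraic} if it is a $\Zl$-linear combination of classes of subvarieties. By the Kummer sequence, the cokernel of $\NS(Z)\otimes\Zl\to H^2(Z,\Zl(1))$ is torsion-free. So a class in $H^2$ is algebraic as soon as a nonzero multiple is.

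\begin{lem}\label{lem:birational}
Let $a\colon W\to X$ be a birational morphism of smooth projective threefolds over $k$. Then $w-a^*a_*w$ is algebraic for every $w\in H^4(W,\Zl(2))$.
\end{lem}

\begin{proof}
The operator $1-a^*a_*$ is induced by a cycle on $W\times W$ whose components do not dominate the first factor. Each component lifts birationally to $Z\times W$, where $Z$ is a resolution of its image in the first factor. Its action factors through $H^4(Z,\Zl(2))$, which is zero or is generated by the class of a point, since $\dim Z\leq2$.
\end{proof}

\subsection{Elliptic surfaces of analytic rank one}

The following is a consequence of the Gross--Zagier formula over function fields. See \cite{ulmer} for the earlier approach in characteristic $p>3$.

\begin{thm}[{\cite{qiu}}]\label{thm:heegner}
Let $E$ be an elliptic curve over a global function field $K$. If $L(E,s)$ has a simple zero at $s=1$, then $E(K)$ has rank one.
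\end{thm}

Let $S\to\Gamma$ be a genus one fibration from a smooth projective surface to a smooth projective curve, both geometrically connected over $\F_Q$. Let $E$ be the Jacobian of its generic fiber. Assume that $b_1(S_k)=b_1(\Gamma_k)$, which holds if $j(E)$ is nonconstant. Let $T\subset H^2(S_k,\Ql(1))$ be the span of an ample class and the components of the fibers, and put $P=T^\perp$. The Leray spectral sequence gives
\begin{equation}\label{eqn:leray}
H^2(S_k,\Ql(1))=T\oplus P,\qquad P\cong H^1(\Gamma_k,\jmath_*V_\ell E),
\end{equation}
where $\jmath$ is the inclusion of the locus of good reduction. Thus $L(E,s)=\det(1-Q^{1-s}F\mid P)$, where $F$ is the geometric Frobenius \cite{tate}.

\begin{lem}\label{lem:rank_one}
If the eigenvalue $1$ of $F$ on $P$ has algebraic multiplicity at most one, then $\Pic(S)\otimes\Zl\to H^2(S_k,\Zl(1))^F$ is surjective.
\end{lem}

\begin{proof}
Suppose that $P^F\neq0$. By Theorem~\ref{thm:heegner} there is a divisor $D$ on $S$ whose restriction to the generic fiber has degree zero and infinite order. If its class were in $T$, then a multiple of $D$ would be algebraically equivalent to a vertical divisor. This is impossible because $\Pic^0(\Gamma_k)\to\Pic^0(S_k)_{\mathrm{red}}$ is an isogeny. Hence $T^F\oplus P^F$ is spanned by divisors, and this also holds when $P^F=0$.

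An invariant integral class therefore lies in $(\NS(S_k)\otimes\Zl)^F=\NS(S_k)^F\otimes\Zl$. Finally, $\Pic(S)\to\NS(S_k)^F$ is surjective by Lang's theorem and the vanishing of $\Br(\F_Q)$.
\end{proof}

\subsection{Monodromy}

Let $U$ be a smooth geometrically connected variety over $\F_q$. By Chebotarev's theorem, the Frobenius elements at closed points of any dense open subset of $U$ are dense in $\pi_1(U)$.

Let $V$ be a lisse $\Ql$-sheaf on $U$ that is orthogonally self-dual and pure of weight zero. The group $\pi_1(U_k)$ acts semisimply on $V$ \cite[3.4.1]{weil2}, so the Zariski closure $G$ of its image is reductive. Fix an embedding $\Ql\subset\mathbb C$. The traces of Frobenius on $V$ are real, and the trace formula and \cite{weil2} give
\begin{equation}\label{eqn:moments}
\limsup_{Q\to\infty}\ \biggl|\frac1{\#U(\F_Q)}\sum_{b\in U(\F_Q)}\tr(F_b\mid V)^r\biggr|=\dim\,(V^{\otimes r})^G,
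\end{equation}
where $Q$ runs through the powers of $q$. We will use the following case of Larsen's eighth moment conjecture.

\begin{thm}[{\cite[Theorem 1.4]{guralnick-tiep}}]\label{thm:larsen}
Let $V$ be a nondegenerate quadratic space of dimension $\geq5$ in characteristic zero, and let $G\subset\mathrm O(V)$ be a closed subgroup with reductive identity component. If $\dim\,(V^{\otimes8})^G\leq105=\dim\,(V^{\otimes8})^{\mathrm O(V)}$, then $G\supset\SO(V)$.
\end{thm}

\section{One-cycles over $\overline{\F}_p$}\label{sec:closure}

In this section we prove Theorem~\ref{thm:closure}. Fix a class $\beta\in H^4(X,\Zl(2))$ with a nonzero algebraic multiple. We must show that $\beta$ is algebraic. We change the model in \S\ref{sec:model}, move $\beta$ onto a surface in \S\ref{sec:surface}, compute the monodromy of this surface in \S\ref{sec:monodromy}, and specialize it in \S\ref{sec:specialization}.

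\subsection{Choice of a model}\label{sec:model}

Let $E$ be the Jacobian of $X_\eta$ and let $\cond$ be its conductor divisor on $Y$. Since $p\geq5$, the coefficient of a curve in $\cond$ is $0$, $1$, or $2$ according as the reduction is good, multiplicative, or additive.

\begin{assumption}\label{assumption:model}
In addition to hypothesis~\ref{item:rank}, the following hold.
\begin{enumerate}
\item\label{item:minimal} Over each codimension one point of $Y$, $X$ is the minimal regular model of $X_\eta$, and $f$ is smooth at some point of the fiber.
\item\label{item:contracted} $\beta\cdot D=0$ for each prime divisor $D\subset X$ that $f$ contracts to a point.
\item\label{item:ample} $f_*\beta$ is the class of a very ample divisor $L$ such that $\cond\cdot L$ is odd, any eight distinct points impose independent conditions on $|L|$, and $L\cdot(K_Y+L)\geq b_2(X)+5$.
\end{enumerate}
\end{assumption}

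\begin{lem}\label{lem:model}
It suffices to show that $\beta$ is algebraic under Assumption~\ref{assumption:model}.
\end{lem}

\begin{proof}
Hypothesis~\ref{item:rank} does not depend on the smooth projective models of $X$ and $Y$. Indeed, a birational morphism changes $H^2$ only by exceptional divisors, and these do not dominate $Y$.

We begin with two blowups whose purpose is to control the parity in~\eqref{item:ample}. Let $\Delta\subset Y$ be a curve along which $j$ has a pole, let $c$ be its coefficient in $\cond$, and let $y\in\Delta$ be general. By~\ref{item:local} and the regularity of $X$, there is a point $x$ over $y$ at which $f$ is smooth. Choose local coordinates $(t,s,z)$ at $x$ with $f=(t,s)$ and $\Delta=(t=0)$. Blow up $x$, and then the point corresponding to the tangent direction $\partial_s$. Let $F_1,F_2$ be the exceptional prime divisors, and let $C\subset F_2\cong\PP^2$ be a line. Replace $X$ by this blowup and $\beta$ by its pullback. Hypothesis~\ref{item:local} still holds, since the original morphism has an \'etale-local section at $y$.

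The divisors $F_1$ and $F_2$ induce the monomial valuations on $k(Y)$ with $(v(t),v(s))=(1,1)$ and $(2,1)$. Near $y$, the monodromy of $V_\ell E$ is tame, and a generator acts by $\pm u$ for a unipotent $u\neq1$. Along a valuation with $v(t)=m$ a generator acts by $(\pm u)^m$. So the conductor exponents at these two valuations are $c$ and $1$.

Next we remove the contracted divisors. Each of the finitely many prime divisors of $X$ contracted to a point induces a multiple of a divisorial valuation on $k(Y)$. Blowing up their centers repeatedly, we obtain $Y'\to Y$ such that no prime divisor of $X$ has a closed point as its center on $Y'$. Take the minimal regular model of $X_\eta$ over the complement of a finite subset of $Y'$, compactify it, and resolve. This gives $f'\colon X'\to Y'$, which satisfies~\eqref{item:minimal} by~\ref{item:local}.

Choose a smooth projective $W$ with birational morphisms $a\colon W\to X$ and $b\colon W\to X'$, and put
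\[
\beta'=b_*a^*\beta,\qquad \gamma=b_*a^*[C].
\]
If $\beta'$ is algebraic, then so is $a^*\beta$ by Lemma~\ref{lem:birational} applied to $b$, and hence so is $\beta$. If $D\subset X'$ is contracted to a point, then $a_*b^*D=0$ by the choice of $Y'$. Thus $\beta'$ and $\gamma$ satisfy~\eqref{item:contracted}.

Let $\cond'$ be the conductor divisor on $Y'$. The components of $a_*b^*f'^*\cond'$ that meet $F_2$ are $F_1$, $F_2$, and the strict transform of $(t=0)$. Their coefficients are $c,1,c$ and their degrees on $C$ are $1,-1,1$. So $\cond'\cdot f'_*\gamma=2c-1$ is odd.

Finally, let $h$ be an ample divisor on $X'$, of degree $n$ on $X_\eta$. For a divisor $M$ on $Y'$, the algebraic class $\gamma_M=h\cdot f'^*M$ satisfies~\eqref{item:contracted} and $f'_*\gamma_M=nM$. The class $f'_*\beta'$ has an algebraic multiple, so it lies in $\NS(Y')\otimes\Zl$. After adding a $\Zl$-linear combination of the $\gamma_M$ to $\beta'$, it is the class of a divisor $L$. Adding $\gamma$ if necessary makes $\cond'\cdot L$ odd. Adding $2\gamma_M$ for a sufficiently ample $M$ then gives~\eqref{item:ample}.
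\end{proof}

\subsection{Moving the class onto a surface}\label{sec:surface}

From now on Assumption~\ref{assumption:model} is in force. For $b\in|L|$ let $\Gamma_b\subset Y$ be the corresponding curve and put $S_b=f^{-1}(\Gamma_b)$.

The surface $S_b$ is smooth for general $b$. Indeed, the geometric generic curve is smooth, it meets $\cond_{\mathrm{red}}$ transversally, and none of its points maps to a closed point of $Y$. In residue characteristic $\geq5$, the minimal regular model of an elliptic curve commutes with every extension of discrete valuation rings of ramification index one, because Tate's algorithm only involves roots of polynomials of degree at most three. By Assumption~\ref{assumption:model}\eqref{item:minimal}, $X$ is \'etale-locally such a model in codimension one on $Y$.

\begin{lem}\label{lem:lift}
For general $b$, the class $\beta$ is the pushforward of a class in $H^2(S_b,\Zl(1))$.
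\end{lem}

\begin{proof}
Put $\Omega=Y\setminus\Gamma_b$, an affine surface. By the Gysin sequence, we need to show that $\beta$ vanishes on $f^{-1}(\Omega)$. Write $R^i=R^if_*\Zl(2)$. The sheaves $R^3$ and $R^4$ have finite support, and $H^i(\Omega,-)=0$ for $i>2$. So the Leray spectral sequence gives an exact sequence
\[
H^2(\Omega,R^2)\longrightarrow H^4(f^{-1}(\Omega),\Zl(2))\longrightarrow H^0(\Omega,R^4).
\]
The second map records the degrees of a class on the contracted divisors. By Assumption~\ref{assumption:model}\eqref{item:contracted}, the restriction of $\beta$ comes from some $\tilde\beta\in H^2(\Omega,R^2)$.

The trace map $R^2\to\Zl(1)$ has kernel supported in dimension $\leq1$. Its cokernel has finite support by Assumption~\ref{assumption:model}\eqref{item:minimal}. By Artin vanishing it induces an isomorphism on $H^2(\Omega,-)$. This isomorphism sends $\tilde\beta$ to $(f_*\beta)|_\Omega=[\Gamma_b]|_\Omega=0$, so $\tilde\beta=0$.
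\end{proof}

\subsection{The variable cohomology}\label{sec:monodromy}

Choose $\F_q$ over which $f$, $L$, and generators of $\NS(X)$ are defined. Let $U\subset|L|$ be a sufficiently small dense open subset over $\F_q$, and fix $b_0\in U(k)$. Then $\pi_1(U)$ acts on $H=H^2(S_{b_0},\Zl(1))$. It preserves the decomposition $H\otimes\Ql=T\oplus P$ of \eqref{eqn:leray}, and it acts on $T$ through a finite group. By semisimplicity there is an orthogonal decomposition
\[
P=A\oplus V,\qquad A=P^{\pi_1(U_k)}.
\]

\begin{lem}\label{lem:constant_part}
No eigenvalue of Frobenius on $A$ is a root of unity, and every class in $H$ that pushes forward to $\beta$ is orthogonal to $A$. The dimension of $V$ is odd and at least five.
\end{lem}

\begin{proof}
The total space of the family $\{S_b\}_{b\in|L|}$ is a projective bundle over $X$. By the global invariant cycle theorem \cite[\S6.2]{bbd}, $A$ is the projection to $P$ of the image of $H^2(X,\Ql(1))$. Write the latter group as $H'\oplus H''$, where $H'$ is the sum of the generalized eigenspaces of Frobenius for roots of unity, and $H''$ is the sum of the others. By~\ref{item:rank}, $H'$ restricts into $T$. The restriction of $H''$ is orthogonal to $T$, so it equals $A$. Since $\beta$ has an algebraic multiple, it is orthogonal to $H''$. This proves the first two statements.

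Frobenius is an isometry of $A$ with no eigenvalue $\pm1$, so $\dim A$ is even. Also $\dim A\leq b_2(X)$. The Grothendieck--Ogg--Shafarevich formula gives
\[
\dim P=4g(\Gamma_b)-4+\cond\cdot L=2L\cdot(K_Y+L)+\cond\cdot L,
\]
and the last statement follows from Assumption~\ref{assumption:model}\eqref{item:ample}.
\end{proof}

\begin{prop}\label{prop:open}
The image of $\pi_1(U_k)$ in $\mathrm O(V)(\Ql)$ is open.
\end{prop}

\begin{proof}
Let $Y^\circ\subset Y$ be the open set over which $f$ is smooth. For $y\in Y^\circ(\F_Q)$ put $a(y)=Q+1-\#X_y(\F_Q)$. Then $|a(y)|\leq2\sqrt Q$. Since $j$ is nonconstant, $R^1f_*\Ql$ is geometrically absolutely irreducible on $Y^\circ$, so $\sum_ya(y)^2\sim Q^3$ as $Q\to\infty$.

Choose an $\F_Q$-rational section $s$ of $L$ uniformly at random, and define
\[
\xi_y=-\frac{a(y)}Q\Bigl(\mathbf 1_{s(y)=0}-\frac1Q\Bigr),\qquad \Xi=\sum_{y\in Y^\circ(\F_Q)}\xi_y.
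\]
The $\xi_y$ have mean zero, and any eight of them are independent. Moreover
\[
\sum_y\mathbb E[\xi_y^2]\to1,\qquad \max_y\mathbb E[\xi_y^2]\to0,\qquad \sum_y\mathbb E|\xi_y|^r=O(Q^{1-r/2})\quad(r\geq3).
\]
When we expand $\Xi^8$, only the $105$ pairings of the eight factors contribute in the limit. Hence $\mathbb E[\Xi]=0$, $\mathbb E[\Xi^2]\to1$, and $\mathbb E[\Xi^8]\to105$.

The section $s$ defines a point $b\in U(\F_Q)$ with probability $1-O(1/Q)$. By the Cauchy--Schwarz inequality, the average of $\Xi$ over $U(\F_Q)$ tends to $0$. By positivity, the average of $\Xi^8$ over $U(\F_Q)$ is at most $105+o(1)$. For $b\in U(\F_Q)$, the trace formula on $\Gamma_b$ and \eqref{eqn:leray} give
\[
\Xi=\tr(F_b\mid V)+\mu_Q+O(1/Q),
\]
where $\mu_Q=\tr(F_Q\mid A)+Q^{-2}\sum_ya(y)$ does not depend on $b$. Since $V$ has no geometric invariants, \eqref{eqn:moments} with $r=1$ shows that $\mu_Q\to0$. Then \eqref{eqn:moments} with $r=8$ and Theorem~\ref{thm:larsen} show that the Zariski closure of the image contains $\SO(V)$. The Lie algebra of the image is therefore a nonzero ideal of the simple Lie algebra $\mathfrak{so}(V)$, so the image is open.
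\end{proof}

\subsection{Specialization}\label{sec:specialization}

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
The algebraic classes form a closed, Galois-stable submodule of $H^4(X,\Zl(2))$. So it is enough to show that $\beta$ is congruent to an algebraic class modulo $\ell^N$ for every $N$.

By Lemmas~\ref{lem:lift} and~\ref{lem:constant_part}, $\beta$ is the pushforward of a class $u\in H$ whose image in $H\otimes\Ql$ is $t+v$, with $t\in T$ and $v\in V$. Changing $u$ by an element of $\ell^NH$, we may assume that $\langle v,v\rangle\neq0$.

By Proposition~\ref{prop:open}, the image of $\pi_1(U_k)$ has finite index in the image of $\pi_1(U)$ in $\GL(T\oplus V)$. So some element of $\pi_1(U)$ of positive integer degree acts trivially on $T\oplus V$. It has no eigenvalue $1$ on $A$. The space $v^\perp\subset V$ has even dimension, so every open subgroup of $\SO(v^\perp)(\Ql)$ contains an element with no eigenvalue $1$. Multiplying by a suitable element of $\pi_1(U_k)$, we obtain $g\in\pi_1(U)$ such that
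\begin{itemize}
\item $g$ acts trivially on $T$ and has no eigenvalue $1$ on $A$, and
\item $g$ acts on $V$ with determinant $1$ and with $1$ as a simple eigenvalue.
\end{itemize}
The eigenvector is $v$. An isometry of determinant $1$ of an odd-dimensional space always has the eigenvalue $1$. So both properties hold for all $g'$ close to $g$, and $g'$ fixes a vector $v'\in V$ close to $v$.

By Chebotarev's theorem we may take $g'$ to be a Frobenius element at a closed point $b\in U$, so close to $g$ that $t+v'$ is the image of a class $u'\in u+\ell^NH$. Lemma~\ref{lem:rank_one} applies to $S_b$. It shows that the transport of $u'$ to $(S_b)_k$ has an algebraic multiple, and so is algebraic. Hence the pushforward of $u'$ is algebraic, and it is congruent to $\beta$ modulo $\ell^N$. This proves that the cokernel of \eqref{eqn:geometric} is torsion-free.

If $Y$ satisfies the Tate conjecture, then the generalized eigenspaces for roots of unity in $H^2(Y,\Ql(1))$ are spanned by divisors \cite{tate}. By~\ref{item:rank} the same is true for $X$. By hard Lefschetz, every class in $H^4(X,\Zl(2))$ fixed by a power of Frobenius then has an algebraic multiple, and so is algebraic.
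\end{proof}

\begin{cor}\label{cor:cubics}
Let $Y$ be a smooth projective surface over $k$, and let $X\subset\PP^2\times Y$ be a smooth ample divisor of degree $3$ on the first factor, with nonconstant $j$-invariant. Then the conclusions of Theorem~\ref{thm:closure} hold for $X$.
\end{cor}

\begin{proof}
Hypothesis~\ref{item:rank} follows from the Lefschetz hyperplane theorem. If $X$ contained $\PP^2\times\{y\}$, its equation would be $y_1G_1+y_2G_2$ in local coordinates at $y$, and $X$ would be singular where $y_1=y_2=G_1=G_2=0$. So all fibers are curves. If the fiber over the generic point of a curve $(t=0)$ had no smooth point, it would be a triple line. The equation would then be $\lambda^3+tG$ up to a unit, and $X$ would be singular where $t=\lambda=G=0$. So~\ref{item:local} holds.
\end{proof}

\section{One-cycles over finite fields}\label{sec:finite}

In this section we prove Theorem~\ref{thm:finite} and Corollary~\ref{cor:main}. Let $X\subset\PP^2\times Y$ be a smooth ample divisor over $\F_q$ of degree $3$ on the first factor. If $Y=\PP^2$, let $B$ be the dual plane. If $Y=\PP^1\times\PP^1$, let $B\cong\PP^1$ be either of the two rulings. Each $b\in B$ gives a curve $\Gamma_b\subset Y$, whose preimage $S_b\subset X$ is an ample divisor in $\PP^2\times\Gamma_b\cong\PP^2\times\PP^1$.

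\subsection{Vanishing cycles}

\begin{defn}\label{defn:general}
We call $X$ \defi{general} if for each choice of $B$ the general $S_b$ is smooth and, outside a subset of codimension two in $B$, every singular $S_b$ has exactly one singular point, which is an ordinary double point.
\end{defn}

For $e\geq1$ the system $|\mathcal O(3,e)|$ on $\PP^2\times\PP^1$ is very ample and has a member with an ordinary double point. So its members that are neither smooth nor one-nodal have codimension $\geq2$ \cite[Expos\'e XVII]{sga7}. The restriction of equations from $\PP^2\times Y$ to $\PP^2\times\Gamma_b$ is surjective. A dimension count now shows that a dense open set of $X$ is general. We assume from now on that $X$ is general.

Let $U\subset B$ be the locus where $S_b$ is smooth, and let $S$ be a geometric fiber over $U$. By the Lefschetz hyperplane theorem, $H^1(S,\F_\ell)=H^3(S,\F_\ell)=0$. So $H=H^2(S,\Zl(1))$ is a unimodular lattice with an action of $\pi_1(U)$. Let $N\subset H$ be spanned by the hyperplane class $h$ of $\PP^2$ and the fiber class $\varphi$, and put $V=N^\perp$. Again by the Lefschetz theorem, $N$ is a direct summand of rank two, and $N/\ell$ is the image of $H^2(X_k,\F_\ell(1))$. The group $\pi_1(U)$ acts trivially on $N$. Since $\varphi^2=0$ and $h\cdot\varphi=3$, we have $H\otimes\Ql=(N\oplus V)\otimes\Ql$.

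Pulling back to the family of surfaces over $U$ and using its Leray spectral sequence, we obtain a map
\begin{equation}\label{eqn:cocycle}
H^3(X,\F_\ell(1))\longrightarrow H^1(\pi_1(U),H/\ell).
\end{equation}

Let $M\subset B_k$ be a general line (so $M=B_k$ if $B$ is a ruling), and put $M^\circ=M\cap U_k$. As $M$ is simply connected, $\pi_1(M^\circ)$ is topologically generated by its inertia subgroups. By the Picard--Lefschetz formula \cite[Expos\'e XV]{sga7}, each of them acts on $H$ through the group of order two generated by a reflection
\[
s_\delta(x)=x+\langle x,\delta\rangle\delta,\qquad\delta\in V,\quad\langle\delta,\delta\rangle=-2.
\]
We call the classes $\delta$ that arise in this way \defi{vanishing cycles}.

\begin{lem}\label{lem:vanishing}
The vanishing cycles span $V$. The map $H^3(X_k,\F_\ell(1))\to H^1(\pi_1(M^\circ),H/\ell)$ is injective, and every class in its image restricts to zero on each inertia subgroup.
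\end{lem}

\begin{proof}
We use $\F_\ell(1)$ coefficients. Let $\tilde X\to M$ be the total space of the pencil, which is either $X_k$ or its blowup along a smooth fiber of $X_k\to Y_k$. Let $\tilde X^\circ$ be the preimage of $M^\circ$. For a singular member $S_t$, the group $H^3(S_t)$ is the cokernel of $\langle-,\delta\rangle\colon H/\ell\to\F_\ell$. It vanishes, because $\langle\delta,\delta\rangle=-2$ forces $\delta\notin\ell H$. By proper base change this gives the statement about inertia.

By duality $H^3_{S_t}(\tilde X)=0$. Hence the composite
\[
H^3(X_k)\to H^3(\tilde X)\to H^3(\tilde X^\circ)=H^1(\pi_1(M^\circ),H/\ell)
\]
is injective, and $H^2(\tilde X)\to H^2(\tilde X^\circ)\to(H/\ell)^{\pi_1(M^\circ)}$ is surjective. The exceptional divisor, if there is one, restricts to $\varphi$. So the invariants in $H/\ell$ are $N/\ell$. They are also the vectors orthogonal to all vanishing cycles. Therefore the vanishing cycles span $V/\ell$, and hence $V$.
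\end{proof}

\subsection{Elements with one new fixed vector}

\begin{lem}\label{lem:minimal_element}
There is an element $g_0\in\pi_1(U)$ of degree one such that $g_0-1$ induces an isomorphism $H/N\to V$.
\end{lem}

\begin{proof}
Choose $g_0$ of degree one whose fixed space $\Phi\subset H/\ell$ has the least dimension. Then $\Phi\supset N/\ell$, and the image of $g_0-1$ on $H/\ell$ is $\Phi^\perp$.

Suppose that $\Phi\neq N/\ell$. By Lemma~\ref{lem:vanishing}, some vanishing cycle $\delta$ is not in $\Phi^\perp$. If $x\in H/\ell$ is fixed by $s_\delta g_0$, then $(g_0-1)x=-\langle g_0x,\delta\rangle\delta$. The left side lies in $\Phi^\perp$, so both sides vanish, and $x\in\Phi\cap\delta^\perp$. This contradicts minimality.

Thus $g_0-1\colon H/N\to V$ is an isomorphism modulo $\ell$ between free $\Zl$-modules, so it is an isomorphism.
\end{proof}

For each vanishing cycle $\delta$ choose $x_\delta\in H$ with $g_0x_\delta=x_\delta+\delta$. Since $g_0$ is an isometry, $\langle x_\delta,\delta\rangle=1$. It follows that
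\[
s_\delta g_0x_\delta=x_\delta+\delta+(1-2)\delta=x_\delta.
\]
The next lemma says that $x_\delta$ is a limit of algebraic classes.

\begin{lem}\label{lem:approximation}
Let $\sigma$ be an inertia element acting as $s_\delta$. There are closed points $b_i\in U$, Frobenius elements $g_i$ at $b_i$, and classes $x_i\in H^{g_i}$ coming from $\Pic(S_{b_i})\otimes\Zl$, such that $g_i\to\sigma g_0$ and $x_i\to x_\delta$. The $b_i$ can be chosen in any dense open subset of $U$.
\end{lem}

\begin{proof}
Put $g=\sigma g_0$ and $V'=V\otimes\Ql$. Every isometry $g'$ of $V'$ satisfies
\[
\det g'=(-1)^{\codim V'^{g'}}.
\]
The element $g_0$ has no fixed vector in $V'$, and $g$ differs from it by a reflection. So $V'^g$ is a line. By the determinant formula and semicontinuity, $V'^{g'}$ is a line for all $g'$ near $g$. The saturated lattices $H^{g'}$ then have constant rank three, so they vary continuously with $g'$.

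If $W\subset V'$ is stable under $\pi_1(U)$, then each vanishing cycle lies in $W$ or in $W^\perp$, and so $V'=W\oplus W^\perp$. Hence $\pi_1(U)$ acts semisimply on $V'$, and the Zariski closure of its image is reductive. In a reductive group in characteristic zero, the semisimple elements contain a dense open subset of every connected component. So there are elements arbitrarily close to $g$ that act semisimply on $V'$. For these, and for all elements near them, $1$ is a simple eigenvalue on $V'$.

By Chebotarev's theorem there are Frobenius elements $g_i\to g$ with this property. The space $P$ of \eqref{eqn:leray} is contained in $V'$. So by Lemma~\ref{lem:rank_one}, all of $H^{g_i}$ comes from $\Pic(S_{b_i})\otimes\Zl$.
\end{proof}

\subsection{Surjectivity of the cycle map}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The group $H^4(X,\Zl(2))/\ell$ injects into $H^4(X,\F_\ell(2))$. By Poincar\'e duality over $\F_q$, the latter is dual to $H^3(X,\F_\ell(1))$. By Nakayama's lemma it suffices to show that a class $\alpha\in H^3(X,\F_\ell(1))$ that pairs to zero with every one-cycle on $X$ is zero.

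Let $c\colon\pi_1(U)\to H/\ell$ be a cocycle representing the image of $\alpha$ under \eqref{eqn:cocycle}. Let $g$ be a Frobenius element at a closed point $b\in U$, and let $D$ be a divisor on $S_b$. By the Hochschild--Serre spectral sequence for $S_b$, the pairing of $\alpha$ with the pushforward of $D$ is $\pm\langle c(g),[D]\rangle$. Therefore
\begin{equation}\label{eqn:orthogonal}
\langle c(g),[D]\rangle=0.
\end{equation}

The cocycle $c$ defines a homomorphism from $\pi_1(U)$ to the finite group $(H/\ell)\rtimes\GL(H/\ell)$. By Bertini's theorem we can choose the line $M$ so that $\pi_1(M^\circ)$ and $\pi_1(U_k)$ have the same image in this group. Choose $g_0$ as in Lemma~\ref{lem:minimal_element}.

Taking $D=h$ and $D=\varphi$ in \eqref{eqn:orthogonal} and using Chebotarev's theorem, we see that $c$ takes values in $V/\ell=(g_0-1)(H/\ell)$. After subtracting a coboundary we may assume that $c(g_0)=0$.

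Let $\sigma$ be an inertia element acting as $s_\delta$. By Lemma~\ref{lem:vanishing}, $c$ is a coboundary on the inertia group, so $c(\sigma)=\lambda\delta$ for some $\lambda\in\F_\ell$. Apply \eqref{eqn:orthogonal} to the classes $x_i$ of Lemma~\ref{lem:approximation} and pass to the limit. This gives
\[
0=\langle c(\sigma g_0),x_\delta\rangle=\langle c(\sigma),x_\delta\rangle=\lambda.
\]
So $c$ vanishes on $g_0$ and on all such $\sigma$. These elements generate the image of $\pi_1(U)$ in the finite group above, so $c=0$.

By Lemma~\ref{lem:vanishing}, $\alpha$ vanishes on $X_k$. Frobenius acts trivially on $H^2(X_k,\F_\ell(1))$, so $\alpha$ is given by an element
\[
a\in H^1(\F_q,H^2(X_k,\F_\ell(1)))=H^2(X_k,\F_\ell(1)).
\]
Its image under \eqref{eqn:cocycle} is represented by $g\mapsto\deg(g)\,a|_S$. We have shown that this cocycle is a coboundary $g\mapsto(g-1)w$. The vector $w$ is then invariant under $\pi_1(U_k)$, so it lies in $N/\ell$, and hence $a|_S=0$. By the Lefschetz theorem, restriction to $S$ is injective if $Y=\PP^2$. If $Y=\PP^1\times\PP^1$, the restrictions for the two rulings are jointly injective. In both cases $a=0$, so $\alpha=0$.
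\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The torsion subgroup of the cokernel of \eqref{eqn:arithmetic} is the quotient of $H^3_{\mathrm{nr}}(X,\Ql/\Zl(2))$ by its maximal divisible subgroup \cite[Th\'eor\`eme 2.2]{ct-kahn}. This gives~\eqref{item:unramified}.

The approximation statement in~\eqref{item:local_global} holds whenever \eqref{eqn:arithmetic} is surjective for a smooth projective model of $Z$ over $\PP^1$; see \cite[Corollary (8-6)]{saito} and \cite[Proposition 3.2]{ct}. The group $H^4(X,\mathbb Z_3(2))$ surjects onto $H^4(X_k,\mathbb Z_3(2))$, which is identified with $\mathbb Z_3^3$ by the degrees on the three factors. So $Z$ has a zero-cycle of degree prime to $3$. It also has the zero-cycle $h\cdot\varphi$ of degree $3$, and hence one of degree one.

For~\eqref{item:sections}, take $\ell=3$. By Lemmas~\ref{lem:vanishing} and~\ref{lem:minimal_element}, the $x_\delta$ and $N$ span $H$. The class $\varphi$ is primitive and $\langle N,\varphi\rangle=3\mathbb Z_3$, so $\langle x_\delta,\varphi\rangle$ is a unit for some $\delta$. By Lemma~\ref{lem:approximation}, for a Zariski dense set of $b$ the generic fiber of $S_b\to\Gamma_b$ has a divisor of degree prime to $3$. Such a plane cubic has a divisor of degree one, and therefore a rational point by Riemann--Roch.
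\end{proof}

\begin{rem}\label{rem:hypersurfaces}
In the proof of Theorem~\ref{thm:finite}, the genus one fibration is needed only to apply Lemma~\ref{lem:rank_one}. For a smooth hypersurface in $\PP^4$, the same argument can be applied to sections by hypersurfaces of a fixed degree $\geq2$. It reduces the strong integral Tate conjecture to the Tate conjecture for those sections on whose vanishing cohomology $1$ is a simple eigenvalue of Frobenius. These are the classes forced by parity, and we do not know how to prove that they are algebraic.
\end{rem}

\end{document}
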